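\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathcal U}
\newcommand{\ka}{\kappa}

\begin{document}
\title[The spherical unitary dual of $U(p,q)$]
{The spherical unitary dual of $U(p,q)$ and its extension to line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=U(p,q)$, $p\le q$, and let $D=G/K$ be the matrix ball. We classify, for all $p$ and $q$, the irreducible unitary representations of $G$ that contain a one-dimensional $K$-type. In particular we find all positive definite spherical functions on $D$. A parameter is coded by a word whose letters are finite sets of positive integers, and unitarity is equivalent to explicit order and parity conditions on two such words. For the line bundle of degree $\nu$ the unitary set depends only on $p$ and $q-p-|\nu|$. The complementary series found by G.~Zhang in tensor products of holomorphic representations are words with one letter.
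\end{abstract}
\maketitle

\section{Introduction}

The positive definite spherical functions on a symmetric space $G/K$ were classified by Kostant \cite{Ko} in rank one, by Vogan \cite{V86} for the general linear groups, and by Barbasch \cite{B10} for the split classical groups. Groups that are far from split behave differently. For the matrix ball $D=U(p,q)/U(p)\times U(q)$ the short roots have multiplicity $2(q-p)$, and there are complementary series whose length grows with $q-p$. Knapp and Speh \cite{KS} found them for $p=2$. In higher rank, families of such representations have been found inside holomorphic representations by Neretin and Olshanski \cite{NO} and by Neretin \cite{Ne}. Zhang \cite{Z} constructed a class of them as discrete components of the tensor product of a scalar holomorphic representation with its conjugate. It is natural to ask what the whole spherical unitary dual is.

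In this paper we answer that question for all $p$ and $q$. More generally we classify the irreducible unitary representations of $U(p,q)$ with a one-dimensional $K$-type, that is, the positive definite spherical functions for all homogeneous line bundles on $D$. We attach to a real parameter $x$ a word $W(x)$. We then form a second parameter $x^+$ by adjoining to $x$ a long string of consecutive numbers. The representation is unitary if and only if $W(x)$ and $W(x^+)$ both satisfy three elementary conditions; see Theorem \ref{main}. Singular, half-integral and isolated parameters are all included.

Necessary conditions for unitarity were known from graded Hecke algebras \cite{B04,BCP,CT}, from Shimura operators \cite{SZ}, and from Wong's proof of the fundamental parallelepiped conjecture for $U(p,q)$ \cite{W}. The spherical case with $q-p\le1$ belongs to Barbasch's comparison with Hecke algebras, and we claim no novelty there or for $p\le2$. We know of no earlier classification for general $p$ and $q$. We do not treat the groups $SO(p,q)$ and $Sp(p,q)$, which are also considered in \cite{Z}, nor line bundles of non-integral degree.

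The proof has two parts. In Sections 3 and 4 we use only the $K$-types on which $U(q)$ acts by a fixed character. Positivity on these does not depend on $q$ or on the line bundle, and we determine it completely. In Section 5 a theta lift exchanges $q-p$ with the degree of the bundle and takes $x$ to $x^+$. It gives the second necessary condition and the inductive step for sufficiency. Deforming parameters after inserting Stein complementary series is a method of Tadi\'c and Barbasch; see \cite{B10,MT}. The determinant computation in \S4.2 is modelled on Jantzen's sum formula. The proof that the lift is unitary follows \cite{Li,HLS,BMSZ}.

The main symbols are the following.
\begin{enumerate}
\item $d=q-p$, the degree $\nu\in\N=\{0,1,\dots\}$, and $\ka=\frac12(d+1-\nu)$.
\item $[a,b]=\{a,a+1,\dots,b\}$ is a \emph{string}; it is empty if $b<a$. We put $[k]=[1,k]$ and $[k]^*=[k-1]\cup\{k+1\}$.
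\item $\times$ and $\rtimes$ denote normalized parabolic induction to $GL(k,\C)$ and to $U(p,q)$.
\item $L(x)$ is the irreducible representation with parameter $x$, and $\U(d,\nu)$ is the set of real $x$, of any length $p$, for which it is unitary.
\item $w_k\in\{0,\frac12\}$ is the \emph{wall} congruent to $k/2$ modulo $\Z$.
\item Two sets are \emph{nested} if one contains the other. Unions of parameters are taken with multiplicity. Congruences $\equiv$ are modulo $2$.
\end{enumerate}

\section{Preliminaries}

\subsection{Spherical representations}

Let $G=U(p,q)$, $K=U(p)\times U(q)$ and $\chi_\nu=\det^{\nu/2}\boxtimes\det^{-\nu/2}$. For odd $\nu$ we pass to the double cover on which $\det^{1/2}$ is defined; tensoring with this character brings us back to $U(p,q)$. Up to such twists and complex conjugation, every one-dimensional $K$-type is some $\chi_\nu$.

For a set $A$ of $k$ numbers in one coset of $\Z$, let $F_A$ be the finite-dimensional spherical representation of $GL(k,\C)$ with infinitesimal character $(A,A)$. It is a character when $A$ is a string. We write $t$ for $F_{\{t\}}=|z|^{2t}$, and $1$ for the character $\det^{-\nu/2}$ of $U(d)$. The principal series
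$$I(x)=x_1\times\dots\times x_p\rtimes1$$
contains $\chi_\nu$ once, with vector $v_0$. Let $L(x)$ be the irreducible subquotient containing $v_0$. Every irreducible representation containing $\chi_\nu$ is some $L(x)$, and $x$ is unique up to permutations and signs \cite{Sh}. The infinitesimal character is
\begin{equation}\label{inf}
x\cup(-x)\cup C,\qquad C=[1-\ka-\nu,\ka-1].
\end{equation}
We use the following standard facts.
\begin{itemize}
\item[(F1)] Parabolic induction to $G$ or $GL(k,\C)$ preserves irreducibility if no root of the nilradical is integral for the infinitesimal character \cite{SV,Re}.
\item[(F2)] The spherical unitary representations of $GL(k,\C)$ are the products of unitary twists of the representations $F_A$ and $F_{A+s}\times F_{A-s}$, where $A=-A$ is a string and $0<s<\frac12$. All such products are irreducible \cite{V86}.
\item[(F3)] If $\nu=0$ and $\operatorname{Re}x_1\ge\dots\ge\operatorname{Re}x_p\ge0$, then $v_0$ generates $I(x)$ \cite{Ko}. An irreducible spherical representation of $GL(k,\C)$ is a quotient of the principal series with decreasing exponents.
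\item[(F4)] We normalize the standard intertwining operators to fix $v_0$, or the spherical vector. In a one-parameter family they are then holomorphic and invertible wherever the induced representation is irreducible. (Consider the leading Laurent coefficient.)
\end{itemize}

For complex $x$ we may take $\operatorname{Im}x_i\ge0$. By \cite[Theorem 16.10]{Kn}, $L(x)$ is unitary if and only if the real coordinates form a unitary parameter and, for each $\eta>0$, those with imaginary part $\eta$ form a parameter listed in (F2). From now on $x$ is real.

Then $L(x)$ has an invariant Hermitian form with $\langle v_0,v_0\rangle=1$. Let $\mathcal H\subset U(\mathfrak g)$ be the symmetrization of the harmonic polynomials on $\mathfrak p$. The vectors $hv_0$, $h\in\mathcal H$, span $L(x)$ \cite{KR}. On each $K$-type the form thus pulls back to a Hermitian matrix which is polynomial in $x$, and whose rank is the multiplicity in $L(x)$. This gives:
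\begin{itemize}
\item[(F5)] Positivity on a given set of $K$-types is a closed condition on $x$. It is constant along any path on which the $K$-multiplicities of $L(x)$ are constant.
\end{itemize}

\subsection{Words and the classification}

A number $t\notin\frac12\Z$ has \emph{position} $\operatorname{dist}(t,\Z)\in(0,\frac12)$ and \emph{level} $\lceil2|t|\rceil$. For $0<\epsilon<\frac12$ the coset $\epsilon+\Z$ has one element of each level $j\ge1$, and its sign is $(-1)^{j-1}$. As $\epsilon$ tends to the wall $w_k$, the absolute values of the elements of levels $k$ and $k+1$ collide.

A \emph{letter} is a finite non-empty set $S$ of positive integers. Let $S(\epsilon)\subset\epsilon+\Z$ be the set with these levels. A \emph{word} is a finite sequence of letters $S_i$. We picture them between the two walls, at positions $0<\epsilon_1<\epsilon_2<\dots<\frac12$, and the word then has parameter $\bigcup_iS_i(\epsilon_i)$.

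The word $W(x)$ of an arbitrary $x$ is formed as follows. Take all $x_i\ge0$ and a small $\delta>0$.
\begin{enumerate}
\item Replace each $0$ by $\delta$. If a positive $t\in\frac12\Z$ occurs $m$ times, replace $\lceil m/2\rceil$ copies by $t-\delta$ and the others by $t+\delta$.
\item At each position write down, for $i=1,2,\dots$, the set of levels that occur there at least $i$ times, as long as it is non-empty.
\item List these letters by increasing position.
\end{enumerate}
Letters of equal position are nested, and their order will turn out to be immaterial.

The letters $[k]$ are \emph{short}, and the others are \emph{long}. We say that $S$ \emph{straddles} $k\ge1$ if $S$ and $[k]$ are not nested. These $k$ run from the \emph{first gap} of $S$, the least positive integer not in $S$, to $\max S-1$.

\begin{definition}
A word is \emph{admissible} if every letter $S$ satisfies:
\begin{itemize}
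\item[(A1)] The elements of $S$ beyond its first gap have the same parity.
\item[(A2)] If $S$ straddles $k$, no letter between $S$ and $w_k$ straddles $k-1$ or $k+1$.
\item[(A3)] If $S$ straddles $k$, the number of letters of cardinality $k$ between $S$ and $w_k$ is even.
\end{itemize}
\end{definition}
Given (A2), the letters counted in (A3) can only be $[k]$ and $[k]^*$.

\begin{theorem}\label{main}
Let $x\in\mathbb R^p$. Choose $M\in\ka+\Z$ with $M>1+|\ka|+\max|x_i|$, and put
$$x^+=x\cup[1-\ka,M].$$
Then $L(x)$ is unitary if and only if $W(x)$ and $W(x^+)$ are admissible. If all $|x_i|<\ka$, it suffices that $W(x)$ be admissible.
\end{theorem}

Increasing $M$ only extends one letter beyond the reach of all the others, so the condition does not depend on $M$.

\section{Irreducibility and deformation of words}

\subsection{Some irreducible induced representations}

Let $\Pi$ be induced from an irreducible finite-dimensional representation of a Levi subgroup. Its infinitesimal character is a union of sets, one for each general linear factor of the complexified Levi subgroup. We call them the \emph{columns} of $\Pi$. Thus $F_A\rtimes1$ has columns $A,-A,C$. For $GL(k,\C)$ we work with the holomorphic and the antiholomorphic columns separately.

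\begin{lemma}\label{transl}
Suppose the family of columns containing $t$ and the family containing $t+1$ are nested. Let $\Pi'$ be obtained by interchanging $t$ and $t+1$ in all columns. If all composition factors of $\Pi'$ are isomorphic, the same is true of $\Pi$.
\end{lemma}

\begin{proof}
Let $E$ be the exact functor that tensors with the standard representation and projects so that one entry $t$ becomes $t+1$. Let $E'$ be the opposite functor. On the Grothendieck group $[E,E']$ is the multiplicity of $t+1$ minus that of $t$, as one sees on coherent families \cite[Chapter 7]{V81}. By symmetry we may assume that every column containing $t+1$ contains $t$. Let $r$ columns contain $t$ but not $t+1$. Then $E'\Pi=0$ and $E^r\Pi=r!\,\Pi'$. Each composition factor $N$ of $\Pi$ is killed by $E'$, so $E'^rE^rN=(r!)^2N$. Each $E^rN$ is a multiple of the one factor of $\Pi'$. Hence the classes of all the $N$ are proportional.
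\end{proof}

\begin{proposition}\label{irr}
The following representations are irreducible.
\begin{itemize}
\item[(a)] $F_{A_1}\times\dots\times F_{A_r}$, if any two of the $A_i$ are nested or lie in different cosets of $\Z$.
\item[(b)] $F_A\rtimes1$, where $A\subset\frac12\Z$ and all elements of $A\setminus(-A)$ have the same sign, provided that $A\not\subset\ka+\Z$ or $A\subset[1-\ka,\ka-1]$.
\item[(c)] $F_{[-\mu,\mu]}\rtimes L([\ka,\mu])$, if $\mu\in\ka+\Z$ and $\mu>|\ka-\frac12|$.
\end{itemize}
\end{proposition}

\begin{proof}
Each of them has a $K$-type of multiplicity one. So it is enough to show that all composition factors are isomorphic.

(a) By (F1) and a twist we may assume that all $A_i$ lie in $\frac14+\Z$. By Lemma \ref{transl} we may replace them by strings with centres $\pm\frac14$. The resulting product, multiplied by its Hermitian dual, is irreducible by (F2). Hence so is the product itself.

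(b) Consider the columns $A$, $B=-A$ and $C$. Either $C$ lies in another coset or it contains $A\cup B$. So the only interchange that Lemma \ref{transl} does not allow is that of a point of $A\setminus B$ with a point of $B\setminus A$. These two sets already lie on opposite sides of $0$. We can therefore turn $A$ and $B$ into strings, keeping the inclusion $A\cup B\subset C$ if it holds. We arrive at a representation induced from a character of $GL(p,\C)$ and an irreducible representation of $U(d)$. Such a representation is irreducible if $A\not\subset\ka+\Z$ or $A\cup B\subset C$. This is the criterion of Lee and Loke \cite{LL}, and of Lee \cite{Lee} for $d=0$, written in terms of columns.

(c) Here $L([\ka,\mu])$ is the scalar holomorphic representation of $U(p,q)$ with Wallach parameter $\nu$, where $p=\mu-\ka+1$. We have $k:=2\mu+1=p+q-\nu$ and $\nu<q$. Its associated variety consists of the matrices of rank at most $r=\min(\nu,p)$ in $\mathfrak p^+$ \cite{FK}. The signed Young diagram of this orbit has $r$ equal rows of length two, and $p-r$ positive and $q-r$ negative rows of length one.

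The wave front set of the induced representation is obtained by adding two boxes to each of the $k$ longest rows \cite{BV,B00}. This gives a single diagram: if $\nu\le p$ there are exactly $k$ rows, and if $\nu>p$ all rows of length one have the same sign. Its column lengths are $(k,k,k,\nu)$ and $(q,k,k,p)$ respectively.

By \eqref{inf} the infinitesimal character is a union of four nested strings of just these lengths. Two are $[-\mu,\mu]$. The other two are $[-\mu,\mu]$ and $[1-\ka-\nu,-\ka]$ if $\nu\le p$, and $[1-\ka-\nu,\mu]$ and $[-\mu,-\ka]$ if $\nu>p$. So the diagram has the shape attached to the maximal ideal with this infinitesimal character. Every composition factor therefore has this ideal as annihilator and the closure of this orbit as wave front set. For integral infinitesimal character these two invariants determine an irreducible representation of a unitary group (\cite{BV}, \cite[Theorem 6.1]{Tr}).
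\end{proof}

\subsection{Stable unitarity}

We call the $K$-types $\chi_\nu\otimes(V\boxtimes1)$, $V\in\widehat{U(p)}$, \emph{stable}. We call $x$ \emph{stably unitary} if the form on $L(x)$ is positive on all of them.

\begin{lemma}\label{indep}
Stable unitarity of $x$ does not depend on $(d,\nu)$.
\end{lemma}

\begin{proof}
Fix $V$. The multiplicity space of $\chi_\nu\otimes(V\boxtimes1)$ in $I(x)$ is the zero weight space of $V^*$. The normalized intertwining operators on it do not depend on $(d,\nu)$. Indeed, those of the permutations involve only the action of $SU(p)$ on $V$. That of $x_p\mapsto-x_p$ is the identity, since zero weight vectors have type $\chi_\nu$ for the subgroup $U(1,1+d)$.

By \cite{KR} the map $h\mapsto hv_0\in I(x)$ is given on this $K$-type by a square polynomial matrix $P_{d,\nu}(x)$. The form is $P_{d,\nu}(-x)^*P_{d,\nu}(x)$. Two such matrices transform in the same way under the Weyl group, so $Q=P_{d',0}^{-1}P_{d,\nu}$ is invariant. By (F3) it is regular where $\operatorname{Re}x$ is dominant, so it is a polynomial.

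If $\nu=0$, the same holds for $Q^{-1}$. If $d=d'$, then $\det P_{d,\nu}$ and $\det P_{d,0}$ have the same leading term. This term is the determinant of the evaluation of harmonic polynomials on the $K$-orbit of $x$, which is non-zero for regular $x$ \cite{KR}. So in both cases $\det Q$ is a non-zero constant. Since $Q(-x)=Q(x)$, the forms are congruent.
\end{proof}

\subsection{Moves on words}

The wall lying in $\ka+\Z$ will be called \emph{critical}, and the other one \emph{free}. Fix a parameter $x_0\subset\ka+\Z$, possibly empty, which we call the \emph{core}. By (F1), the representation attached to a word and the core is
\begin{equation}\label{LW}
F_{S_1(\epsilon_1)}\times\dots\times F_{S_r(\epsilon_r)}\rtimes L(x_0).
\end{equation}
By Proposition \ref{irr}(a) this stays irreducible when nested letters share a position. In the next proposition ``positive'' means either unitary throughout or stably unitary throughout. By (F5) it is a property of the word and the core.

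\begin{proposition}\label{moves}\leavevmode
\begin{itemize}
\item[(M1)] Interchanging adjacent nested letters does not affect positivity.
\item[(M2)] A positive word stays positive when adjacent letters $S,T$ are replaced by $S\cup T$ and $S\cap T$. An empty letter is dropped.
\item[(M3)] Inserting or deleting an adjacent pair $[k],[k]$ does not affect positivity.
\item[(M4)] Let $S$ be the letter next to a wall, and let $A$ be the limit of $S(\epsilon)$ at that wall. Suppose $x_0=y\cup x_1$, where $F_A\rtimes L(x_1)$ and all $F_A\times(\pm y_i)$ are irreducible. Then moving $S$ through the wall does not affect positivity. If $A=-A$ is a string, neither does deleting $S$.
\end{itemize}
\end{proposition}

\begin{proof}
(M1) and (M2) follow from (F5) by letting two positions meet.

If $\sigma$ is a unitary spherical representation, the induced form on $\sigma\rtimes L$ is positive if and only if the form on $L$ is. For stable $K$-types this holds because $V\boxtimes1$ restricts to a sum of types $V_1\boxtimes V_2\boxtimes1$ of $U(k)\times U(p-k)\times U(q-k)$, and every $V_2$ occurs with $V_1$ trivial. For (M3), put the two letters at one position. We get the irreducible representation $F_{A+s}\times F_{A+s}\rtimes L\cong F_{A+s}\times F_{A-s}\rtimes L$, with $A=-A$ a string and $|s|<\frac12$. Now use (F2).

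For (M4), let $L$ be the representation attached to the remaining letters and the core. Adjoin the coordinates of those letters to $y$. Then $L$ is a subquotient of $\tau=y_1\times\dots\times y_l\rtimes L(x_1)$. The operator $F_{A+s}\rtimes\tau\to F_{-A-s}\rtimes\tau$ is composed of the operators for $F_{A+s}\times y_i$, for $F_{A+s}\rtimes L(x_1)$ and for $y_i\times F_{-A-s}$. By (F4) it is holomorphic and invertible at $s=0$. Standard operators are functorial, so it passes to $F_{A+s}\rtimes L$. It defines there a continuous family of non-degenerate Hermitian forms, whose signature is the same for small $s$ of either sign. If $A=-A$, then at $s=0$ the middle factor is the identity and the outer factors cancel. The form is then the induced one.
\end{proof}

We use (M4) for two operations.
\begin{itemize}
\item The \emph{flip} at $w_k$ interchanges $[k-1]\cup T$ and $[k-1]\cup(T-1)$. Here $k\ge0$, $T\subset k+1+2\N$ and $1\notin T$.
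\item The \emph{deletion} of $[k]$ takes place at $w_{k-1}$.
\end{itemize}
By Proposition \ref{irr}(b) both are always allowed at the free wall. They are allowed at the critical wall if there is no core and the letters involved lie in $[2\ka]$. By Proposition \ref{irr}(c), the letter $[2\mu+1]$ may also be deleted at the critical wall when
\begin{equation}\label{top}
\mu>|\ka-\tfrac12|,\qquad [\ka,\mu]\subset x_0,\qquad |t|\le\mu\ \text{ for all }t\in x_0 .
\end{equation}

For stable unitarity we may take $\nu=0$, $d$ large and no core, by Lemma \ref{indep}. All flips and deletions are then allowed.

\begin{lemma}\label{push}
A parameter $x$ is stably unitary if and only if the word $W(x)$ is.
\end{lemma}

\begin{proof}
Take $\nu=0$ and $d$ large. Let $c(t)$ be the multiplicity of $t$ in $x\cup(-x)$. In each of the two cosets in $\frac12\Z$ put
$$A_i=\{t>0:c(t)\ge2i-1\}\cup\{t\le0:c(t)\ge2i\}.$$
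Then $\pm A_{i+1}\subset A_i$. Up to sign, the $A_i$ are the limits as $\delta\to0$ of the letters of $W(x)$ at the corresponding wall. By (F1) and (F5) it suffices to show that $\Pi=\prod F_{A_i}\rtimes1$, taken over both cosets, is irreducible. By Proposition \ref{irr}(a),(b) we can permute the factors and replace each $A_i$ by $-A_i$. So $\Pi$ is isomorphic to its Hermitian dual, and it remains to show that $v_0$ generates it.

We treat the sets in order of increasing size, collecting factors $0$ at the far right. Move the next set $A$ to the right of the untreated ones. By (F3), $F_A$ is a quotient of $F_{A^+}\times F_{A^-}$, where $A^+$ is the positive part of $A$ and $A^-$ is the rest. The factor $F_{A^-}$ commutes with the zeros already collected: if there are any and $A\subset\Z$, then $0\in A^-$. So Proposition \ref{irr}(b) lets us replace $A^-$ by $-A^-$. Let $B$ be the positive part of $-A^-$. Then $F_{-A^-}$ is $F_B$ or a quotient of $F_B\times0$. Move $F_{A^+}$ and $F_B$ to the left of the untreated sets, which contain them or lie in the other coset.

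In the end $\Pi$ is a quotient of $\sigma\times0\times\dots\times0\rtimes1$. Here $\sigma$ is a product over positive sets which are nested within each coset, so it is irreducible. By (F3), $v_0$ generates.
\end{proof}

\section{The stably unitary parameters}

\subsection{Admissible words are unitary}

\begin{proposition}\label{suff}
If $\ka>0$, every admissible word with letters in $[2\ka]$ is unitary.
\end{proposition}

\begin{proof}
We use induction on the sum of $\max S$ over the long letters. If all letters are short, they are nested and can be deleted one at a time.

Call a long letter \emph{lowerable at $w_k$} if it is $[k-1]\cup T$ with $k\ge0$, $T\subset k+1+2\N$ and $1\notin T$. By (A1), every other long letter is $[k-1]\cup T$ with $k\ge2$ and $T\subset k+2+2\N$.

\emph{Case 1: some letter is lowerable.} Among those lowerable at a given wall, let $S=[k-1]\cup T$ be the nearest to it. Put $m=\max S$, so that $m\equiv k-1$. No letter between $S$ and $w_k$ straddles any $j\in[k-1,m]$. Indeed, (A2) for $S$ excludes $j\not\equiv k$. Such a letter would then be $[j]^*$ with $j\equiv k$, which is lowerable at the same wall.

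So each letter between $S$ and $w_k$ lies in $[k-1]$, or contains $[m]$, or is $[j]$ with $k\le j<m$. The letters $[j]$ can be moved freely in this stretch. We delete those with $j\not\equiv k$ at $w_k$. Those with $j\equiv k$ are even in number by (A3), and we delete them by (M3). Now move $S$ to the wall by (M1) and flip it to $S'=[k-1]\cup(T-1)$.

The new word is admissible. The deleted letters entered each count (A3) in even numbers. The letters overtaken by $S$ straddle nothing in $[k-1,m]$ and have cardinality outside $[k,m-1]$. On the other hand $|S|$ and the integers straddled by $S$ lie in $[k,m-1]$. So the change of order affects no condition. Finally $S'$ satisfies (A1), has the cardinality of $S$, and straddles only integers that $S$ straddles. The induction hypothesis applies.

\emph{Case 2: no letter is lowerable.} Choose a long letter $S=[k-1]\cup T$ with first gap $k$ minimal. Replace it by the adjacent letters $S'=[k-2]\cup T$ and $[k-1]$. Order these two so that (A3) holds for $S'$ at $k-1$.

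The letters between $S'$ and $w_{k-1}$ do not straddle $k-2$, by minimality. They do not straddle $k$, by (A2) for $S$ at $k+1$. If another letter straddles $j$ and has $S$ between itself and $w_j$, then $j>\max S$ by (A2) and minimality, so the replacement does not affect it. Thus the new word is admissible. Since $S'$ is lowerable and $\max S'=\max S$, it is unitary by Case 1. By (M2) we recover the original word with an extra letter $[k-2]$ if $k>2$. That letter is nested with all others and can be deleted.
\end{proof}

\subsection{A determinant formula}

We let the monomial $e_{m_1}\cdots e_{m_p}$ in indeterminates $e_m$, $m\in\Z$, stand for the multiplicity function on $\widehat{U(p)}$ of the representation induced from the character $(m_1,\dots,m_p)$ of the torus. These functions are linearly independent, also modulo $2$, since each has its own lowest type with multiplicity one. Products correspond to induction.

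Put $\Delta_{A,A'}=\det(e_{a-a'})_{a\in A,a'\in A'}$ and $\Delta_A=\Delta_{A,A}$. Such a minor is non-zero modulo $2$, since its antidiagonal term occurs only once. Write $(a,a')$ for the character $z^a\bar z^{a'}$. In the Grothendieck group,
\begin{equation}\label{char}
F_A=\sum_{w\in\operatorname{Sym}(A)}\operatorname{sgn}(w)\prod_{a\in A}(a,wa).
\end{equation}
So $F_A$ has multiplicity function $\Delta_A$. For a letter $S$ we write $\Delta_S=\Delta_{S(\epsilon)}$, which does not depend on $\epsilon$. The stable $K$-types of a word $W$ have multiplicities $\Delta_W=\prod\Delta_{S_i}$. Let $N_W(V)$ be the number of negative squares of the form on the multiplicity space of $V$.

\begin{lemma}\label{cross}
Let $W'$ be obtained from $W$ by interchanging adjacent letters $S,T$. Suppose that $T(\epsilon)\setminus S(\epsilon)$ is a single point, and that $S(\epsilon)\setminus T(\epsilon)$ lies on one side of it. Then
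$$N_W-N_{W'}\equiv\Delta_W\bigl(1-Y(S,T)\bigr),\qquad Y(S,T)=\frac{\Delta_{S\cup T}\Delta_{S\cap T}}{\Delta_S\Delta_T}.$$
If $S\setminus T$ is also a single point, then $Y(S,T)\not\equiv1$.
\end{lemma}

\begin{proof}
Put $A=S(\epsilon)$ and $B=T(\epsilon)$. The form on $F_{A+u}\times F_B\rtimes L$ is given by the normalized operator
$$R(u):F_{A+u}\times F_B\to F_B\times F_{A+u},$$
followed by three operators that are holomorphic and invertible at $u=0$ by (F1) and (F4). So it is enough to compute the parity of the order of $\det R(u)$ on each type.

For the unnormalized operator this order is additive in each of the two representations. By \eqref{char} it can therefore be computed on principal series, where the operator factors through $GL(2,\C)$. For $(a+u,a'+u)\times(b,b')$ put $\lambda=\frac12(a-b+a'-b')+u$ and $m=\frac12|a-b-a'+b'|$. The classical formula for the eigenvalue on the type of spin $j\ge m$ is, up to a constant,
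$$\frac{(\lambda-m-1)(\lambda-m-2)\cdots(\lambda-j)}{(\lambda+m)(\lambda+m+1)\cdots(\lambda+j)}.$$
Its order at $u=0$, as a function of the type, is $(\mathbf 1_{a>b}-\mathbf 1_{a'\le b'})\,e_{b-a'}e_{a-b'}$. Summing, we get the order
$$\sum_{a>b}\Delta_{A[a\to b],A}\,\Delta_{B[b\to a],B}-\sum_{a\le b}\Delta_{A,A[a\to b]}\,\Delta_{B,B[b\to a]},$$
where $a\in A$, $b\in B$, and the brackets denote the replacement of a row or column.

The terms with $a=b$ give $-|A\cap B|\Delta_A\Delta_B$. The others vanish unless $a\notin B$ and $b\notin A$, and they do not contain the trivial type. Normalizing thus removes exactly the terms with $a=b$. By hypothesis the remaining terms all lie in one of the two sums. They add up to $\pm(\Delta_A\Delta_B-\Delta_{A\cup B}\Delta_{A\cap B})$. To see this, take the Schur complement of the block $A\cap B$ and expand $\Delta_{A\cup B}$ along the row or column $b$. If $A\setminus B$ is a single point there is one term, a product of two minors.
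\end{proof}

\subsection{Stably unitary words are admissible}

\begin{theorem}\label{stable}
A word is stably unitary if and only if it is admissible. Hence $x$ is stably unitary if and only if $W(x)$ is admissible.
\end{theorem}

\begin{proof}
The second statement follows from the first by Lemma \ref{push}. Admissible words are stably unitary by Proposition \ref{suff} and Lemma \ref{indep}. For the converse we use three operations on stably unitary words.

\emph{Cutting.} By (M3) and (M2) a letter $S$ may be replaced by $S\cup[j]$, $S\cap[j]$ and $[j]$. Repeating this, we can replace $S$ by short letters. We can also replace it by a \emph{window} $[i-1]\cup(S\cap[j])$, together with short letters $[m]$ having $m<i$ or $m\ge j$. Put $\eta_k(S)=|S\cap\{k,k+1\}|$. Cutting preserves $\sum\eta_k$ modulo $2$, and $\eta_k([m])$ is odd only for $m=k$. For a letter $S$ that straddles $k$, consider the property
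$$(P_k)\qquad\text{the sum of $\eta_k$ over the letters between $S$ and $w_k$ is even.}$$
It is not affected by cutting other letters, or by cutting $S$ to a window with $i\le k<j$.

\emph{Clearing.} Suppose $S$ is the only long letter. A short letter $[m]$ can be moved to $w_{m-1}$ and deleted, unless $S$ straddles $m$ and $[m]$ lies between $S$ and $w_m$. Those remaining can be deleted in pairs. So all of them disappear if $(P_m)$ holds, and one is left if it fails.

\emph{Touching a wall.} By (F5) and Lemma \ref{push}, we may move a letter next to a wall onto it and take the word of the limit. At $w_{k-1}$ this sends both $[k-1]\cup\{j\}$ and $[k-2]\cup\{k,j\}$, where $j>k$, to $[k-1]\cup\{j'\}$. Here $j'\in\{j-1,j\}$ and $j'\equiv k+1$.

In Steps 1 and 2, $S$ straddles $k$ and $j$ is the least element of $S$ above $k$.

\emph{Step 1: $(P_k)$ holds if $k\notin S$.} We use induction on $j-k$. Cut $S$ to $[k-1]\cup\{j\}$ and all other letters to short ones. By induction $(P_m)$ holds for $k<m<j$. If $(P_k)$ fails, clearing leaves two letters, with $[k]$ between $[k-1]\cup\{j\}$ and $w_k$. In the opposite order they form an admissible word. So $N$ vanishes for both orders, contrary to Lemma \ref{cross}.

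\emph{Step 2: $(P_k)$ holds if $k\in S$ and $k-1\notin S$.} Cut $S$ to $[k-2]\cup\{k,j\}$ and all other letters to short ones. Step 1 applies to the other integers straddled by this window. If $(P_k)$ fails, clearing leaves the window and one letter $[k]$, on the side of $w_k$. Let the window touch $w_{k-1}$. The result contradicts Step 1.

\emph{Step 3: (A1) holds.} Otherwise take the first two consecutive elements $k<j$ of $S$ beyond its first gap that have opposite parity. Then $k-1\notin S$. By cutting and clearing, the single letter $[k-2]\cup\{k,j\}$ is stably unitary.

Up to sign its parameter is $A\cup\{t\}$. Here $A$ is a string of length $k-1$ with centre $s\in(-1,-\frac12)$, and $t=s+\frac k2+J$ for an integer $J\ge1$. The type $V=(J,0,\dots,0,-J)$ of $U(k)$ occurs once in $F_{A\cup\{t\}}$ and once in $t\times F_A$.

The form on $t\times F_A\rtimes1$ is given by a product of four operators. The two that change signs are the identity on stable types, because $\chi_\nu$ is the only stable type of $t\rtimes1$ and of $F_A\rtimes1$. The other two are cosine transforms on $\mathbb P^{k-1}(\C)$, with parameters $t-s$ and $t+s$. By the Funk--Hecke formula the form on $V$ is
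$$\prod_{i=0}^{J-1}\frac{\frac k2+i-(t-s)}{\frac k2+i+(t-s)}\cdot\frac{\frac k2+i-(t+s)}{\frac k2+i+(t+s)}.$$
We have $t-s=\frac k2+J$ and $\frac k2+J-2<t+s<\frac k2+J-1$. So the sign is $(-1)^J(-1)^{J-1}=-1$, a contradiction.

By (A1), Steps 1 and 2 cover every straddled integer. Thus $(P_k)$ always holds.

\emph{Step 4: (A2) holds.} Otherwise, exchanging the roles of the two letters if necessary, there are $S,T$ and $k$ as follows: $T$ straddles $k$, $S$ straddles $k+1$, and $S$ lies between $T$ and $w_k$. Take $k$ maximal. Then $T$ does not straddle $k+2$.

Cut all other letters to short ones. Cut $T$ to its window at $k$ and $S$ to its window at $k+1$, as in Steps 1 and 2. Using $(P)$, delete the short letters that block $T$ from $w_{k+1}$ and $S$ from $w_k$. Then let each touch that wall. Now
$$T=[k]^*,\qquad S=[k]\cup\{j\},\quad j\equiv k,\quad j\ge k+2.$$
Delete short letters once more. Since $\eta_k(S)=\eta_{k+1}(T)=1$, property $(P)$ shows that exactly two remain. Read from $w_k$, the word is
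$$W=([k],\,S,\,T,\,[k+1]).$$

The word $W_0=(T,[k],[k+1],S)$ is admissible. We pass from it to $W$ by interchanging $T$ with $[k]$, then $[k+1]$ with $S$, and then $T$ with $S$. Lemma \ref{cross} applies each time. In the last case $T\setminus S=\{k+1\}$, and the levels in $S\setminus T=\{k,j\}$ both have the sign opposite to that of level $k+1$. Put $Y_1=Y([k],T)$ and $Y_2=Y(S,[k+1])$. The definition of $Y$ gives $Y(S,T)=Y_1Y_2$. Therefore
$$N_W\equiv\Delta_W(3+Y_1+Y_2+Y_1Y_2)\equiv\Delta_W(1+Y_1)(1+Y_2).$$
This is non-zero, since polynomials modulo $2$ form a domain. So $W$ is not stably unitary, a contradiction.

Finally, if a letter straddles neither $k-1$ nor $k+1$, then $\eta_k$ is odd exactly when its cardinality is $k$. So (A2) and $(P_k)$ give (A3).
\end{proof}

By (M1) it follows that admissibility does not depend on the order of letters of equal position.

\section{Theta lifts, holomorphic induction and the classification}

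\subsection{Exchanging $d$ and $\nu$}

Passing from $(d,\nu)$ to $(\nu,d)$ replaces $\ka$ by $1-\ka$.

\begin{proposition}\label{theta}
Let $x\in\U(d,\nu)$ and $M\in-\ka+\N$. Suppose $M\ge-\frac12$ and all $|x_i|<M+1$. Then $x\cup[1-\ka,M]\in\U(\nu,d)$.
\end{proposition}

\begin{proof}
Put $n=p+q$, $p'=p+M+\ka$ and $q'=p'+\nu$, so that $p'+q'=n+2M+1$. Let $\omega$ be the smooth oscillator representation of $G\times G'$, where $G'=U(p',q')$. Its vacuum $v$ has type $\chi_\nu$ for $G$, and type $\chi_d$ for $G'$ up to conjugation. Let $\phi(g)=\langle gv_0,v_0\rangle$ be the spherical function of $L(x)$, and put
$$B(u,u')=\int_G\langle\omega(g)u,u'\rangle\,\overline{\phi(g)}\,dg .$$
Use Cartan coordinates $t_1\ge\dots\ge t_p\ge0$. Put $|t|=\sum t_i$ and $\rho(t)=\sum(n+1-2i)t_i$, so that $\rho(t)\le(n-1)|t|$. The coefficients of $\omega$ are $O(e^{-(p'+q')|t|})$, continuously in $u,u'$ \cite{Li}. The $K$-finite coefficients of $L(x)$ are $O(e^{\xi|t|-\rho(t)})$ for some $\xi<2M+2$. Haar measure is $O(e^{2\rho(t)})$. So $B$ is a continuous $G'$-invariant form.

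We show that $B\ge0$. Split $\C^{p',q'}$ orthogonally into parts of dimensions $n-1$ and $2M+2$, so that $\omega=\omega_1\otimes\omega_2$ on $G$. By the same estimates, $\omega_1$ is tempered \cite{CHH}, and the coefficients of $\omega_2\otimes\overline{L(x)}$ are integrable against Harish-Chandra's function $\Xi$. We apply \cite[Theorem A.5]{HLS}, which says the following. If $a_i$ are $K$-finite vectors in a tempered representation, and $b_i$ are vectors in a unitary representation whose mutual coefficients are integrable against $\Xi$, then $\int_G\langle gz,z\rangle\,dg\ge0$ for $z=\sum a_i\otimes b_i$. This gives $B(u,u)\ge0$ on a dense subspace, and hence everywhere.

Next we show that $B(v,v)>0$. By the integral formula for $\phi$, it is the integral of $\langle\omega(b)v,v\rangle$ against a positive character over the Iwasawa subgroup $AN$. Use the mixed model of $\omega$, on vector-valued functions on $(\C^{p',q'})^p$, in which $v$ is a Gaussian. The group $AN$ has a normal subgroup of Hermitian $p\times p$ matrices $z$. On each of its cosets the coefficient has the form
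$$\int f(y)\,e^{i\operatorname{tr}(z\operatorname{Gram}(y))}\,dy,\qquad f>0 .$$
For almost every coset this is integrable in $z$. The integral is then a positive multiple of the value at $0$ of the density of the image of $f\,dy$ under the Gram map. Since $p\le p'$, there are isotropic $p$-frames, and at these the Gram map is a submersion. So that value is positive.

Thus $g'\mapsto B(\omega(g')v,v)$ is a non-zero positive definite function of one-dimensional type. By \cite{Pr} it has an infinitesimal character, obtained from \eqref{inf} by adjoining $[-M,M]$. As multisets,
$$C\cup[-M,M]=[1-\ka,M]\cup[-M,\ka-1]\cup[1-\ka-\nu,-\ka].$$
The last string is the set $C$ for $(\nu,d)$. So the function is a positive multiple of the spherical function with parameter $x\cup[1-\ka,M]$.
\end{proof}

\subsection{Raising the degree}

\begin{lemma}\label{raise}
Let $x\in\U(d,\nu)$ and $t=\frac12(d+\nu+1)$, and suppose all $|x_i|<t$. Then $x\in\U(d+1,\nu+1)$. If $d=0$, then $x$ and $x\cup\{t\}$ both belong to $\U(0,\nu+2)$.
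\end{lemma}

\begin{proof}
All entries of \eqref{inf} exceed $-t$. Induce cohomologically from $U(p,q)\times U(0,1)$ to $U(p,q+1)$, with new entry $-t$. This is in the good range, so the result is unitary \cite{KV}. The bottom layer $K$-type coming from $\chi_\nu$ has highest weight
$$\bigl(\tfrac{\nu+1}2,\dots,\tfrac{\nu+1}2;\ -\tfrac{\nu+1}2,\dots,-\tfrac{\nu+1}2,\,-t+\tfrac d2\bigr),$$
so it is $\chi_{\nu+1}$. The infinitesimal character identifies the parameter as $x$.

If $d=0$, induce once more, from $U(1,0)\times U(p,p+1)$ with new entry $t$. This is again in the good range. The bottom layer is $\chi_{\nu+2}$, and the parameter is $x\cup\{t\}$.

For $d=0$ the principal series $I(x)$ is the same for $\nu$ and $\nu+2$. The element $\det(\mathfrak p^+)\in U(\mathfrak g)$ maps the line of type $\chi_\nu$ to that of type $\chi_{\nu+2}$, and $\det(\mathfrak p^-)$ maps it back. Their product acts by a Weyl group invariant polynomial whose leading term is a non-zero multiple of $\prod x_i^2$. It vanishes for $x_p=t$, because the two types then lie in different constituents already for $U(1,1)$. So it is a multiple of $\prod(x_i^2-t^2)$, which is non-zero at our $x$. Hence $L(x)$ contains $\chi_{\nu+2}$.
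\end{proof}

\subsection{Proof of Theorem \ref{main}}

If $L(x)$ is unitary, then $x^+\in\U(\nu,d)$ by Proposition \ref{theta}. So $x$ and $x^+$ are stably unitary, and Theorem \ref{stable} gives necessity. The last assertion of the theorem follows from Proposition \ref{suff} and (F5).

We prove sufficiency by induction on $p$, for all $(d,\nu)$ together. Let the core $x_0$ be the part of $x$ in $\ka+\Z$. By (F5) we may replace the rest of $x$ by the parameter of its word. We call these letters \emph{free}, and those coming from $\ka+\Z$ \emph{core letters}. In each word we put the largest core letter next to the critical wall.

For $t\in\ka+\Z$, $t\ge0$, let $c(t)$ and $c^+(t)$ be its multiplicities in $x\cup(-x)$ and in $x^+\cup(-x^+)$. Then $c^+(t)=c(t)+1$ for $|\ka-\frac12|<t\le M$. The largest core letter $\Omega$ of $W(x^+)$ contains $2t>0$ when $c^+(t)\ge1$, and contains $2t+1$ when $c^+(t)\ge2$. Its element $2M$ lies beyond its first gap. So by (A1) there is $\mu\in\ka+\Z$, $\mu\ge-1$, such that $c^+(t)\ge2$ exactly for $t\le\mu$.

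Put $k=2\mu+1$. The free wall is $w_k$, and the critical wall is $w_{k+1}$. The letter $\Omega$ contains $[k]$ and straddles every $j\in[k+2,2M-1]$. The other core letters lie in $[k]$.

\emph{Removal of the large free letters.} By (A2) and the presence of $\Omega$, no free letter straddles any $j\ge k+1$ with $j\not\equiv k$. So a free letter not contained in $[k+1]$ is some $[j]$, or is $[j]^*$ with $j\equiv k$; in both cases $j\ge k+2$. It is nested with all free letters of other cardinalities.

For $j\not\equiv k$ we delete the letters $[j]$ at the free wall. For $j\equiv k$, read the letters of cardinality $j$ from the free wall. By (A3) each $[j]^*$ is preceded by an even number of them. So we can delete those in pairs and flip $[j]^*$ to $[j]$, and repeat. By (A3) for $\Omega$ the total number is even, so finally all are deleted.

These moves do not affect unitarity. They leave both words admissible, since only the largest core letter can now straddle an integer above $k$. We may thus assume that all free letters lie in $[k+1]$.

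Let $x'$ be obtained from $x^+$ by removing the coordinates of $\Omega$. Then $W(x')$ is $W(x^+)$ without $\Omega$, and it is admissible. Its letters lie in $[k+1]$, and all $|x'_i|<\mu+1$. If $\ka>0$ then $\mu\ge\ka-1$, so there are three cases.

\emph{Case 1: $\ka>0$ and $\mu=\ka-1$.} Then $x=x'$ and all $|x_i|<\ka$. This case has been settled.

\emph{Case 2: $\ka\le0$ and $\mu\le-\ka$.} Then $x=x'\cup[-\mu,\mu]\cup T$, where $T$ is a set of positive numbers in $[\mu+1,-\ka]$. If $k\ge0$, then $x'\in\U(k,0)$ by Proposition \ref{suff} and (F5). Hence $x'\cup[-\mu,\mu]\in\U(0,k)$ by Proposition \ref{theta}. If $k=-1$, then $x'$ is empty, and we start from the empty parameter in $\U(0,1)$.

Now use Lemma \ref{raise} to pass repeatedly from $(0,\nu')$ to $(0,\nu'+2)$, adjoining $\frac12(\nu'+1)$ exactly when it lies in $T$. We reach $x\in\U(0,1-2\ka)=\U(0,\nu-d)$. Applying the first part of that lemma $d$ times gives $x\in\U(d,\nu)$.

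\emph{Case 3: $\mu>|\ka-\frac12|$.} Then $\Omega$ comes from the string $[-\mu,M]$, and $x=x'\cup[\ka,\mu]$. By Proposition \ref{theta} it suffices to show that $x'\in\U(\nu,d)$. By induction this holds if the word
$$W'=W(x'\cup[\ka,M])=W(x\cup[\mu+1,M])$$
is admissible. It is obtained from $W(x)$ by replacing the largest core letter $S$ by
$$S^+=S\cup\{k+1,k+3,\dots,2M\}.$$

If $c(\mu)\ge2$, then $S$ contains $k-1$ and $k$, so $S=[k]$ by (A1). In this case put $l=k+1$.

If $c(\mu)=1$, then $\max S=k-1$, and the smaller core letters of both words lie in $[k-2]$. We claim that no free letter straddles $k-1$. If one did, (A2) in $W(x)$ would force $S=[k-1]$. The counts (A3) for that letter at $k-1$ in $W(x)$ and in $W(x^+)$ would then differ by one, which is impossible.

So the free letters not contained in $[k-1]$ are $[k]$, $[k]^*$ and $[k+1]$. Delete the letters $[k+1]$ at the free wall. Eliminate the letters $[k]^*$ by flips, as above. Delete the remaining letters $[k]$ at the critical wall, which is allowed because \eqref{top} holds. This does not affect unitarity, and both words stay admissible. So we may assume that all free letters lie in $[k-1]$, and we put $l=k-1$.

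In both situations all letters of $W'$ other than $S^+$ lie in $[l]$, and $S^+$ satisfies (A1). The conditions on $S^+$ at $j\not\equiv k$ are vacuous, since it is next to the critical wall. The new conditions at $j\equiv k$ have $j>l$, so they hold trivially. The conditions on other letters involve $S$ or $S^+$ only for $j\not\equiv k$, and then $j\le l-2$. The two letters straddle the same integers below $l$, and neither is $[j]$ or $[j]^*$. Hence $W'$ is admissible, and the proof is complete. \qed

\subsection{Consequences}

\begin{corollary}
The set $\U(d,\nu)$ depends only on $d-\nu$. In particular, for $\nu\le q-p$ the unitary parameters of $U(p,q)$ with $K$-type $\chi_\nu$ are those of the spherical unitary dual of $U(p,q-\nu)$.
\end{corollary}

\begin{example}
Let $p=2$ and $0\le x_2\le x_1<\ka$. The admissible words are $(\{1\},\{j\})$ and the single letters $\{i,j\}$ with $i=1$ or $i\equiv j$. So $L(x)$ is unitary if and only if $x_2\le\operatorname{dist}(x_1,\Z)$ or $x_1-x_2$ is a positive integer. These are the triangles and lines of Knapp and Speh \cite{KS}.
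\end{example}

\begin{example}
Let $x$ consist of distinct points of one coset of $\Z$ in the interval $(0,\ka)$. Then $W(x)$ is a single letter whose elements have the same parity, so $L(x)$ is unitary. The discrete components of \cite[Theorem 4.5]{Z} are of this kind, with $\nu=0$ and $x$ a string.
\end{example}

\end{document}
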